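\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,tcolorbox,hyperref}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\tO}{\tilde{\mathcal{O}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\poly}{\mathrm{poly}}

\title{\LARGE\bf Sublinear-depth guarantees for sampling from convex bodies and volume computation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
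We ask how many adaptive rounds of membership queries are needed to sample from a convex body in $\R^d$, or to compute its volume, when the total number of queries is polynomial. The guarantees known to us for general bodies need at least about $d^2$ rounds. We show that a sublinear number suffices. The argument has three parts. (i) We solve strongly monotone variational inequalities (VIs) by iterative regularization when the mapping can only be evaluated near a chosen center. (ii) We write a whole trajectory of the Langevin diffusion as the solution of one such VI. We regularize it in a multiscale norm that dominates the supremum over time, and in which trajectories of successively smoothed potentials stay close. (iii) We combine this with a rounding scheme. For any convex body that contains the unit ball and lies in the ball of radius $R$, the resulting method samples to total variation error $\epsilon$, and computes the volume to relative error $\epsilon$, in $d^{35/36}\log^{\cO(1)}(dR/\epsilon)$ rounds and $\poly(d,\log R,1/\epsilon)$ queries. Neither a warm start nor an initial rounding is assumed.
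\end{abstract}

\section{Introduction}\label{sec:intro}
Consider a convex body $K\subset\R^d$ with $\Ball(0,1)\subseteq K\subseteq\Ball(0,R)$, given by a membership oracle, and let $\pi_K$ be its uniform distribution. For $\epsilon\in(0,1/2)$, the sampling problem is
\begin{align}\label{prob:sample}
\hbox{Find a random point } x \hbox{ with}\quad \TV(\mathrm{law}(x),\pi_K)\le\epsilon,
\end{align}
and the volume problem is
\begin{align}\label{prob:volume}
\hbox{Find a number } \hat v \hbox{ with}\quad \Pr\big(|\hat v/\vol(K)-1|>\epsilon\big)\le\epsilon.
\end{align}
Both can be solved with polynomially many queries~\cite{DFK}. In Nemirovski's parallel oracle model~\cite{Nem}, queries are submitted in rounds, and the queries of a round may depend only on answers from earlier rounds. The number of rounds is the \emph{depth}. Our question is whether \eqref{prob:sample} and \eqref{prob:volume} can be solved in depth $o(d)$ with polynomially many queries. We prove that they can, for $R$ and $1/\epsilon$ polynomial in $d$.

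\subsection{Motivating problem classes}
Two kinds of computation lead to this question.

\subsubsection{Counting and integration}
Many counting problems are volume problems. For example, the number of linear extensions of a partial order on $d$ elements is $d!$ times the volume of its order polytope. Centroids and other integrals over $K$ are estimated from solutions of \eqref{prob:sample}. When membership tests are slow but can be run side by side, the depth determines the waiting time.

\subsubsection{Nonsmooth posterior distributions}
Bayesian models with $\ell_1$ or total variation penalties have convex potentials that are not smooth. As with the boundary of a convex body, the kinks force a discretized diffusion to take very short steps. Section~\ref{sec:path} shows how to compute many such steps at once.

\subsection{Related work and gaps}
Four lines of work bear on the question.

\noindent{\bf (i) Random walks in convex bodies.} After Dyer, Frieze, and Kannan~\cite{DFK}, the query complexity was reduced through better walks, rounding, and annealing~\cite{KLS,LV,CV,JLLV,KVZ}. The best bounds known to us are $\tO(d^2)$ steps per sample for an isotropic body from a warm start~\cite{KVZ}, and $\tO(d^{3.5}+d^3/\epsilon^2)$ queries for the volume~\cite{JLLV}. The volume requires nearly $d^2$ membership queries in total~\cite{RV}.

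\noindent{\bf Gap (i).} Each step of these walks depends on the previous one. Running independent walks side by side does not shorten any of them.

\noindent{\bf (ii) Parallel sampling.} The closest earlier methods also compute a diffusion path in parallel. They use Picard iteration and apply to smooth, strongly log-concave densities~\cite{SL,ACV,ZS}. For a fixed condition number, the optimal depth is $\Theta(\log d)$~\cite{Dog}. Nearly linear lower bounds are known for superpolynomially small error~\cite{ZWS} and for approximate score oracles~\cite{KW}.

\noindent{\bf Gap (ii).} Picard iteration loses a polynomial factor in the condition number, which is infinite for a convex body. The lower bounds do not cover \eqref{prob:sample} at inverse-polynomial accuracy.

\noindent{\bf (iii) Local oracles.} Bubeck et al.~\cite{BJLLS} observed that one round of queries determines the gradient of a Gaussian-smoothed function throughout a ball; see also~\cite{ReSQue}. A convex function can be minimized with $\tO((D/r)^{2/3})$ such balls of radius $r$, where $D$ is the initial distance to the minimizer~\cite{Ball}. For monotone VIs, extrapolated warm starts in anchored proximal iterations have recently given optimal higher-order methods~\cite{ZWZ,ZCP,JY}.

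\noindent{\bf Gap (iii).} These results concern one unknown point. A trajectory has polynomially many points, and each must stay near its own center. In the Euclidean norm, this costs the square root of their number.

\noindent{\bf (iv) Iterative regularization.} Samadi and Yousefian~\cite{SY} solve bilevel VIs by applying the extragradient method to $F+\eta_kH$ with $\eta_k\downarrow0$. A single monotonicity inequality then bounds both the error for the inner mapping $F$ and the metric induced by the outer mapping $H$. They also use the method as an inexact solver inside an outer loop.

\noindent{\bf Gap (iv).} There, $H$ expresses a preference among equilibria and the cost is the number of iterations. To our knowledge, the freedom to choose $H$ has not been used to reduce the depth of a sampler.

\subsection{Contributions}
We take the two-level estimate of~\cite{SY} as our starting point. The inner mapping will encode a diffusion path, and the outer mapping will keep the iterates where one round of queries is informative. Table~\ref{tab:main} lists the results.

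\begin{table}[t]
\centering\small
\caption{Methods and depth bounds, up to logarithmic factors}\label{tab:main}
\begin{tabular}{|c|c|c|c|}\hline
Method & Task & Main assumption & Depth\\\hline
IR-Ball & strongly monotone VI & local oracle of radius $r$ & $(D/r)^{2/3}$\\\hline
IR-Path & Langevin diffusion at time $T$ & Assumption~\ref{as:path} & $B^{1/3}T^{4/9}\sigma^{-5/9}$\\\hline
IR-Sample & problems \eqref{prob:sample} and \eqref{prob:volume} & membership oracle & $d^{35/36}$\\\hline
\end{tabular}
\end{table}

\noindent{\bf (i) Iterative regularization with a local oracle.} We follow the zeros of $F+\eta H$ as $\eta$ is halved, using $\tO((D/r)^{2/3})$ oracle calls (Theorem~\ref{thm:ball}). The extrapolation device is that of~\cite{ZWZ,ZCP,JY}, and we regard this theorem as a tool.

\noindent{\bf (ii) Parallel simulation of nonsmooth diffusions.} We apply that theorem on the space of paths. The new ingredients are the norm that defines $H$ and two estimates showing that the relevant distances are small in this norm (Theorem~\ref{thm:path}). The depth depends only logarithmically on the number of time steps.

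\noindent{\bf (iii) Sampling and volume in sublinear depth.} We solve \eqref{prob:sample} and \eqref{prob:volume} for arbitrary convex bodies in depth $\tO(d^{35/36})$ (Theorem~\ref{thm:main} and Corollary~\ref{cor:volume}). We know of no earlier sublinear bound for either problem.

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} collects the known results that we use. Sections~\ref{sec:ball}, \ref{sec:path}, and \ref{sec:body} develop the three methods in turn, and section~\ref{sec:end} discusses limitations. The lemmas and propositions of our own are proved in the appendix.

\subsection*{Notation}
The Euclidean norm on $\R^d$ is $|\cdot|$, and $\Ball(c,r)$ is a closed ball. The letter $z$ always denotes a standard Gaussian vector, and $f_s(x)\triangleq\E f(x+sz)$. The gauge of a convex body $K$ with $0$ in its interior is $\|x\|_K\triangleq\inf\{t>0: x\in tK\}$. For measures, $\rho\le c\rho'$ means that $\rho(A)\le c\rho'(A)$ for all $A$. A solution of $\mathrm{VI}(X,Q)$ is a point $p\in X$ with $\langle Q(p),y-p\rangle\ge0$ for all $y\in X$. The letter $C$ denotes universal constants. The symbols $\lesssim$ and $\tO$ hide a fixed power of a logarithmic parameter $\ell$, which is specified where they are used. Computation is over the real numbers. Every algorithm is stopped if it exceeds its stated budget.

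\section{Preliminaries}\label{sec:prelim}
We write $C_P(\nu)$ for the Poincar\'e constant of a measure $\nu$.

\begin{lemma}[Known results]\label{lem:known}\em

\noindent(i) \cite{Kla,GM} Every log-concave probability measure $\nu$ on $\R^d$, $d\ge2$, satisfies $C_P(\nu)\le C\log d\,\|\Cov\,\nu\|_{\rm op}$. Every $1$-Lipschitz $G$ satisfies $\E_\nu\exp\big(|G-\E_\nu G|/(C\sqrt{C_P(\nu)})\big)\le2$.

\noindent(ii) \cite{BK} If the uniform distribution on a convex body $L\subset\R^m$, $m\ge2$, has mean zero and identity covariance, then $\E\|z\|_L\le C\log^Cm$.

\noindent(iii) \cite{Wang,BGL} Let $g$ be convex with Lipschitz gradient, let $\nu\propto e^{-g}$ be a probability measure, and let $P_t$ be the semigroup of $dX=-\nabla g(X)dt+\sqrt2\,d\mathcal W$. For bounded measurable $G$,
\[(P_tG(x))^2\le e^{|x-x'|^2/(2t)}P_t(G^2)(x'),\qquad \mathrm{Var}_\nu(P_tG)\le e^{-2t/C_P(\nu)}\,\mathrm{Var}_\nu(G).\]

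\noindent(iv) \cite{Str} Let $A^t$ be the closed $t$-neighborhood of $A$. If probability measures $\rho,\rho'$ satisfy $\rho(A)\le\rho'(A^t)+\delta$ for all closed $A$, then they have a coupling with $\Pr(|X-X'|>t)\le\delta$.

\noindent(v) \cite{LV} A log-concave density on $\R$ with variance $v$ is at most $v^{-1/2}$.
\end{lemma}

\begin{definition}[Standardized measure]\em
A probability measure $\rho$ on $\R^d$ is \emph{standardized} if $|\E_\rho x|\le1/d$ and $\|\Cov\,\rho-I\|_{\rm op}\le1/d$.
\end{definition}

\begin{lemma}\label{lem:geom}\em
There are a constant $d_0$ and numbers $1\le\psi,M\le C\log^Cd$, depending only on $d$, such that the following holds for $d\ge d_0$. Let $\cK\subset\R^d$ be a convex body, let $\varphi:\cK\to[0,d^2]$ be continuous and convex, and suppose that $\rho\propto e^{-\varphi}1_{\cK}$ is standardized.

\noindent(i) The origin is interior to $\cK$, and $\E\|z\|_{\cK}\le M$.

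\noindent(ii) $\E_\rho\exp(\,\big||x|-\sqrt d\,\big|/\psi)\le2$, and $\rho(|G-\E_\rho G|>t)\le2e^{-t/\psi}$ for all $1$-Lipschitz $G$.

\noindent(iii) Any two sets of $\rho$-measure at least $p$ are within distance $2\psi\log(2/p)$ of each other.
\end{lemma}

\section{Strongly monotone VIs with a local oracle}\label{sec:ball}
This section takes place in a finite-dimensional inner product space $E$ with norm $\|\cdot\|$.

\begin{assumption}\label{as:ball}\em
\noindent(a) $F:E\to E$ is $L_F$-Lipschitz and $\alpha$-strongly monotone, and $F(x^*)=0$.

\noindent(b) We are given $a\in E$ and $0<\delta\le r\le D$ with $\|x^*-a\|\le D$.

\noindent(c) After a \emph{call} with center $c$, we can evaluate $F$ with error at most $\tau$ at adaptively chosen points of $\Ball(c,r)$.
\end{assumption}

\subsection{Algorithm outline}
Let $H(x)\triangleq x-a$, let $x_\eta$ be the zero of $F+\eta H$, and let $\Theta\triangleq2+L_FD/(\alpha\delta)$. Algorithm~\ref{alg:ball} moves from $x_{2\eta}$ to $x_\eta$ by proximal steps. These replace the extragradient steps of~\cite{SY}, because we count only oracle calls. Each step starts from a linear extrapolation of the previous two. The regularization makes this prediction accurate on average.

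\begin{algorithm}[H]
\caption{IR-Ball for a strongly monotone mapping $F$}\label{alg:ball}
\begin{algorithmic}[1]
\STATE {\bf input:} $a,D,r,\delta$, and a small universal constant $c_0>0$.
\STATE $\delta':=c_0\delta/\Theta^2$, \ $N:=\lceil(D/r)^{2/3}\rceil$, \ $I:=\lceil(N+1)\log(2D/\delta')\rceil$, \ $x:=a$, \ $\eta:=L_FD/\delta'$
\WHILE{$\eta>\alpha\delta/(2D)$}
\STATE $\eta:=\eta/2$, \ $y_0:=x$, \ $y_{-1}:=x-(x-a)/N$
\FOR{$j=0,\ldots,I-1$}
\STATE $Q_j:=F+\eta H+N\eta(\,\cdot-y_j)$, \ $p:=2y_j-y_{j-1}$
\REPEAT
\STATE $c:=p$; call the oracle at $c$; compute $p$ within $\delta'$ of the solution of $\mathrm{VI}(\Ball(c,r),Q_j)$
\UNTIL{$\|p-c\|\le r/2$}
\STATE $y_{j+1}:=p$
\ENDFOR
\STATE $x:=y_I$
\ENDWHILE
\STATE {\bf return} $x$
\end{algorithmic}
\end{algorithm}

\subsection{Convergence analysis for IR-Ball}
Part (i) of the next lemma is the two-level estimate. Part (ii) turns its outer-level bound into a bound on the prediction errors.

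\begin{lemma}\label{lem:tikh}\em
Let Assumption~\ref{as:ball} hold and let $\eta>0$.

\noindent(i) $\|x_\eta-a\|\le\min\{D,L_FD/\eta\}$ and $\|x_\eta-x^*\|\le\eta D/\alpha$.

\noindent(ii) Let $\bar y_0=x_{2\eta}$ and $\bar y_{-1}=\bar y_0-(\bar y_0-a)/N$. Let $\bar y_{j+1}$ be the zero of $F+\eta H+N\eta(\,\cdot-\bar y_j)$. This zero is an $\frac N{N+1}$-Lipschitz function of $\bar y_j$, and
\[\|\bar y_j-x_\eta\|\le2D\big(\tfrac N{N+1}\big)^j,\qquad \textstyle\sum_{j\ge0}\|\bar y_{j+1}-2\bar y_j+\bar y_{j-1}\|^2\le D^2/N^2.\]
\end{lemma}

\begin{lemma}\label{lem:step}\em
Let $Q$ be continuous and strongly monotone with zero $y$, and let $\bar p$ solve $\mathrm{VI}(\Ball(c,r),Q)$. Then $\|\bar p-y\|^2\le\|c-y\|^2-\|\bar p-c\|^2$. If $\|\bar p-c\|<r$, then $\bar p=y$.
\end{lemma}

\begin{tcolorbox}[colback=blue!5!white,colframe=blue!55!black]
\begin{theorem}[Oracle complexity of IR-Ball]\label{thm:ball}\em
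Let Assumption~\ref{as:ball} hold with $\tau\le\alpha\delta'/4$. Algorithm~\ref{alg:ball} returns $x$ with $\|x-x^*\|\le\delta$. It makes $\cO((D/r)^{2/3}\log^2\Theta)$ calls and $\poly(\Theta)$ evaluations.
\end{theorem}
\end{tcolorbox}

\begin{proof}
Each $Q_j$ is $\alpha$-strongly monotone and $L'$-Lipschitz, with $L'/\alpha\le\poly(\Theta)$. For $\gamma=\alpha/L'^2$, a step along $-\gamma Q_j$ followed by projection onto $\Ball(c,r)$ contracts by the factor $1-\alpha^2/(2L'^2)$. With inexact evaluations, the limiting error of this iteration is at most $2\tau/\alpha\le\delta'/2$. So line 8 needs $\poly(\Theta)$ evaluations.

The while loop makes $S=\cO(\log(\Theta/c_0))$ passes. Initially $\|x-x_\eta\|\le\delta'$, by Lemma~\ref{lem:tikh}(i). When the repeat loop stops, $y_{j+1}$ is within $\delta'$ of the zero of $Q_j$, by Lemma~\ref{lem:step}. By Lemma~\ref{lem:tikh}(ii), within one pass $\|y_j-\bar y_j\|$ exceeds $\|y_0-\bar y_0\|$ by at most $(N+1)\delta'$, and $\|\bar y_I-x_\eta\|\le\delta'$. Hence all these errors are at most $(1+S(N+2))\delta'\le\delta/10$ for small $c_0$. At termination, $\|x-x^*\|\le\delta/10+\eta D/\alpha\le\delta$.

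To count calls, let $\xi_j=\|\bar y_{j+1}-2\bar y_j+\bar y_{j-1}\|$. The repeat loop starts within $\xi_j+r/2\le2D$ of the zero of $Q_j$. In every repetition but the last, $\|\bar p-c\|\ge r/2-\delta'$. Since $\delta'\le c_0r^2/D$, Lemma~\ref{lem:step} shows that such a repetition lowers the squared distance to the zero by at least $r^2/10$. The loop therefore makes at most $6+20\xi_j^2/r^2$ calls. One pass makes at most $6I+20D^2/(Nr)^2=\cO(N\log\Theta)$ calls.
\end{proof}

\section{Langevin paths as strongly monotone VIs}\label{sec:path}
In this section $\ell\triangleq\log(BT/(\sigma\delta))$, and ``polynomial'' means polynomial in $B,T,1/\sigma,1/\delta$.

\begin{assumption}\label{as:path}\em
\noindent(a) $q:\R^d\to[0,\infty)$ is convex and positively homogeneous, and $\E q(z)\le B$, where $B\ge d$.

\noindent(b) $f:\R^d\to[0,\infty)$ is convex, $f(0)=0$, and $f(x+v)\le f(x)+q(v)$ for all $x,v$.

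\noindent(c) $T\ge1$, $\sigma,\delta\in(0,1/2]$, and $0\le\mu\le C\ell/T$.
\end{assumption}

\begin{remark}\label{rem:lip}\em
For a unit vector $\theta$, Jensen's inequality gives $B\ge\E q(\langle z,\theta\rangle\theta)\ge q(\theta)/\sqrt{2\pi}$. So $q$ and $f$ are $3B$-Lipschitz, and $\nabla f_s$ is $(3B/s)$-Lipschitz. By convexity and (b), we also have $f\le f_s\le f+sB$ and $f_s\le f_{2s}\le f_s+sB$.
\end{remark}

Let $g_s(x)\triangleq f_s(x)+\frac\mu2|x|^2$. We want to approximate $X(T)$, where
\begin{align}\label{eq:sde}
dX=-\nabla g_\sigma(X)\,dt+\sqrt2\,d\mathcal W,\qquad X(0)=0.
\end{align}

\subsection{Algorithm outline}
Let $n=2^J$ and $h=T/n$. Draw the noise $W_i=\sqrt2\,\mathcal W(ih)$ in advance. For a path $x=(x_1,\ldots,x_n)\in(\R^d)^n$, set $x_i=0$ for $i\le0$ and define
\begin{align}\label{eq:F}
F_s(x)_i\triangleq\big(2-\tfrac in\big)\big(x_i-x_{i-1}+h\nabla g_s(x_i)-W_i+W_{i-1}\big).
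\end{align}
The zero $X^s$ of $F_s$ is the implicit Euler path for the potential $g_s$. The weights $2-i/n$ make $F_s$ strongly monotone even when $\mu=0$.

One round of queries determines $\nabla f_s$ within distance $s$ of each of $n$ centers. To use it, we need a Hilbert norm that dominates $\max_i|x_i|$. We take
\begin{align}\label{eq:norm}
\|x\|^2=\langle x,Px\rangle\triangleq\sum_{l=0}^JV_l(x),\qquad V_l(x)\triangleq2^{-l}\sum_{i=1}^n|x_i-x_{i-2^l}|^2,
\end{align}
where $P$ is symmetric. Applying IR-Ball to $P^{-1}F_s$ in this norm amounts to following the zeros of $F_s+\eta H$ with the outer mapping $H(x)=P(x-a)$. Algorithm~\ref{alg:path} does this for decreasing $s$, and anchors each level at the path from the previous level.

\begin{algorithm}[H]
\caption{IR-Path for the diffusion \eqref{eq:sde}}\label{alg:path}
\begin{algorithmic}[1]
\STATE {\bf input:} $B,T,\sigma,\mu,\delta$, and a sufficiently large polynomial $n=2^J$.
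\STATE Draw $W$. Set $a:=W$, and let $s$ be the least number $2^j\sigma\ge\sqrt T$ with $j$ an integer.
\WHILE{$s\ge\sigma$}
\STATE $r_s:=s/\sqrt{J+1}$, \ $D_s:=r_s+C\ell^C(BT)^{1/2}(sT)^{1/6}$, \ $\delta_1:=\min\{\delta/2,\sigma\}/\sqrt{J+1}$
\STATE $a:=$ the output of IR-Ball for $P^{-1}F_s$ in the norm \eqref{eq:norm}, with input $(a,D_s,r_s,\delta_1)$
\STATE $s:=s/2$
\ENDWHILE
\STATE {\bf return} $a_n$
\end{algorithmic}
\end{algorithm}

\subsection{Convergence analysis for IR-Path}
The first lemma is a dyadic chaining bound of Rademacher--Menshov type.

\begin{lemma}\label{lem:norm}\em
For all paths $x,y$, we have
\[\max_i|x_i|\le\sqrt{J+1}\,\|x\|,\qquad \tfrac1n\textstyle\sum_i|x_i|^2\le\|x\|^2\le8\sum_i|x_i|^2,\]
and $\sum_i\langle F_s(x)_i-F_s(y)_i,x_i-y_i\rangle\ge\|x-y\|^2/(16n)$.
\end{lemma}

The next lemma is the core of the method. Over long time windows, the paths at two consecutive levels are close to each other. Over short windows, both are close to the noise. Part (i) is analogous to Tanaka's estimate for reflected paths~\cite{Tan}.

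\begin{lemma}\label{lem:paths}\em
Let Assumption~\ref{as:path} hold, let $n$ be polynomial, and write $u_l=2^lh$.

\noindent(i) [Long windows] For all $s>0$ and all $l$, \ $V_l(X^s-X^{2s})\le8sBT^2/u_l$.

\noindent(ii) [Short windows] With probability at least $1-\delta/4$, for all $s\le2\sqrt T$ and all $l$,
\[V_l(X^s-W)\lesssim BT\sqrt{u_l}.\]
\end{lemma}

It remains to implement the oracle, by the reweighting of~\cite{BJLLS,ReSQue}, and to bound the discretization error.

\begin{lemma}\label{lem:oracle}\em
Let Assumption~\ref{as:path} hold.

\noindent(i) Let $s\ge\sigma$, $c\in\R^d$, and $\tau,p\in(0,1)$. Evaluate $f$ at $c$ and at $\poly(B,1/\sigma,1/\tau,1/p)$ independent points $c+sz$, to inverse-polynomial accuracy in these parameters. For any $x\in\Ball(c,s)$ chosen independently of these points, the values give an estimate of $\nabla f_s(x)$ with error at most $\tau$, with probability at least $1-p$.

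\noindent(ii) $\E|X^\sigma_n-X(T)|\le\poly(B,T,1/\sigma)\sqrt h$ for $h\le1$ and $\mu\le1$. For larger $\mu$ the polynomial also involves $\mu$.
\end{lemma}

\begin{tcolorbox}[colback=blue!5!white,colframe=blue!55!black]
\begin{theorem}[Depth of IR-Path]\label{thm:path}\em
Let Assumption~\ref{as:path} hold. The output $\hat X$ of Algorithm~\ref{alg:path} satisfies $\Pr(|\hat X-X(T)|>\delta)\le\delta$. The algorithm makes polynomially many evaluations of $f$, each to inverse-polynomial accuracy, in
\[\tO\big(B^{1/3}\,T^{4/9}\,\sigma^{-5/9}\big)\]
rounds. It also uses polynomially many arithmetic operations.
\end{theorem}
\end{tcolorbox}

\begin{proof}
By Lemma~\ref{lem:oracle}(ii) and Markov's inequality, a polynomial $n$ gives $|X_n^\sigma-X(T)|\le\delta/2$ with probability at least $1-\delta/4$. Then $J=\cO(\ell)$. We work on the event of Lemma~\ref{lem:paths}(ii).

At the first level $\sqrt T\le s\le2\sqrt T$, so $\|X^s-W\|^2\lesssim BT^{3/2}\le BT(sT)^{1/3}$. At each later level, apply part (ii) of Lemma~\ref{lem:paths} to both $X^s$ and $X^{2s}$, and combine it with part (i). Since $\min\{v,w\}\le v^{2/3}w^{1/3}$,
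\[V_l(X^s-X^{2s})\lesssim\min\{BT\sqrt{u_l},\ sBT^2/u_l\}\le BT(sT)^{1/3}.\]
The right side does not depend on $l$, so $\|X^s-X^{2s}\|^2\lesssim BT(sT)^{1/3}$. By induction, the anchor is within $\delta_1\le r_s$ of $X^{2s}$. It is therefore within $D_s$ of $X^s$.

By Lemma~\ref{lem:norm} and Remark~\ref{rem:lip}, $P^{-1}F_s$ is strongly monotone and Lipschitz in the norm \eqref{eq:norm}, and $\Theta$ is polynomial. If $\|x-c\|\le r_s$, then $|x_i-c_i|\le s$ for every $i$. We implement a call with center $c$ by one round. In that round we query, around every $c_i$, a separate batch of points for each evaluation that the call will make. By Lemma~\ref{lem:oracle}(i) and a union bound, all evaluations are accurate enough with probability at least $1-\delta/4$.

By Theorem~\ref{thm:ball}, level $s$ takes $\tO((D_s/r_s)^{2/3})=\tO(1+(BT^{4/3}s^{-5/3})^{1/3})$ rounds. There are $\cO(\ell)$ levels, and the last one dominates. Finally, $|\hat X-X_n^\sigma|\le\sqrt{J+1}\,\delta_1\le\delta/2$.
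\end{proof}

\begin{remark}\em
For $T=1$ and $\sigma=1/B$, the depth is $\tO(B^{8/9})$. Anchoring the last level directly at $W$ would give only $\tO(B)$. Both parts of Lemma~\ref{lem:paths} are thus needed in our proof of a sublinear bound.
\end{remark}

\section{Sampling from convex bodies and volume computation}\label{sec:body}
From now on, $\ell\triangleq\log(dR/\epsilon)$.

\begin{assumption}\label{as:body}\em
\noindent(a) $K$ is a convex body with $\Ball(0,1)\subseteq K\subseteq\Ball(0,R)$, given by a membership oracle.

\noindent(b) $d$ exceeds a universal constant, and $\ell\le d^{1/8}$.
\end{assumption}

\begin{remark}\label{rem:small}\em
Part (b) loses no generality. When it fails, ellipsoidal rounding~\cite{GLS} followed by hit-and-run~\cite{LVcorner} solves \eqref{prob:sample} sequentially with $(d\ell)^{\cO(1)}=\ell^{\cO(1)}$ queries.
\end{remark}

\subsection{Algorithm outline}
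Theorem~\ref{thm:path} is useful only in coordinates where $B$ and the mixing time are both small. We find such coordinates by repeated covariance estimation, as in~\cite{KLS,JLLV}. In some stages we add a Gaussian factor to speed up mixing, as in~\cite{CV}. Progress is measured as follows.

\begin{definition}[$k$-state]\em
A \emph{$k$-state} consists of a convex body $\cK$, affine coordinates, and a measure $\rho$ that satisfies the hypotheses of Lemma~\ref{lem:geom} in these coordinates, with $\pi_{\cK}\le e^k\rho$.
\end{definition}

Suppose that $\E\|z\|_{\cK}\le2M$ in the current coordinates. For $b\in(0,d]$ and $\mu\ge0$, define
\begin{align}\label{eq:target}
\begin{gathered}
q\triangleq8d\,\|\cdot\|_{\cK},\qquad f\triangleq\max\{q-8d,0\},\qquad B\triangleq16dM,\qquad \sigma\triangleq b/B,\\
\nu\propto e^{-f_\sigma-\mu|x|^2/2},\qquad \rho'\triangleq\nu(\,\cdot\mid\cK).
\end{gathered}
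\end{align}
Parts (a) and (b) of Assumption~\ref{as:path} hold, also after moving the origin of $f$ to any point of $\cK$. On $\cK$ we have $0\le f_\sigma\le b$.

The procedure $\mathrm{Refine}(\cK,b,\mu)$ runs many independent \emph{chains} in parallel. A chain runs IR-Path for \eqref{eq:target} and adds $\sqrt\delta\,z$ to the output. It starts at the origin if $\mu>0$, and at an unused sample from the previous call if $\mu=0$. Outputs outside $\cK$ are discarded. Some of the remaining samples are used to estimate the mean and covariance of $\rho'$, and the coordinates are changed so that these estimates become $0$ and $I$. The other samples are kept for the next call. A call \emph{succeeds} if $\rho'$ is standardized in the new coordinates.

\begin{algorithm}[H]
\caption{IR-Sample for problem \eqref{prob:sample}}\label{alg:sample}
\begin{algorithmic}[1]
\STATE {\bf input:} $R$ and $\epsilon$. Set $\cK:=\Ball(0,1)$ and rescale so that $\pi_{\cK}$ has identity covariance.
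\FOR{$i=1,\ldots,\lceil\log_2R\rceil$}
\STATE $\cK:=K\cap\Ball(0,2^i)$, with the ball taken in the original coordinates
\STATE $\mathrm{Refine}\big(\cK,\,d,\,2/(48^2\psi^2d)\big)$
\ENDFOR
\STATE $k:=2d$
\WHILE{$k>2$}
\IF{$k>d^{1/4}$}
\STATE $\bar r:=\sqrt d+2\psi k$, \ $\cK:=\cK\cap\Ball(0,\bar r)$ in the current coordinates, \ $\mu:=1/(16\psi\bar r)$
\ELSE
\STATE $\mu:=0$
\ENDIF
\STATE $\mathrm{Refine}(\cK,k/4,\mu)$, \ $k:=k/2$
\ENDWHILE
\STATE Accept each unused sample $x$ with probability $e^{f_\sigma(x)-1}$, where $f_\sigma$ is that of the last call.
\STATE {\bf return} the first accepted sample, in the original coordinates
\end{algorithmic}
\end{algorithm}

\subsection{Convergence analysis for IR-Sample}
First, few chains are discarded.

\begin{lemma}\label{lem:mass}\em
In \eqref{eq:target}, $\nu(\cK)\ge1/2$ and $\mu\,\E_\nu|x|^2\le2d$.
\end{lemma}

The next two propositions assume that all earlier calls have succeeded. The first tracks the state, and the second bounds the time for which a chain must run.

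\begin{proposition}\label{prop:state}\em
Let Assumption~\ref{as:body} hold. Every call starts with $\E\|z\|_{\cK}\le2M$.

\noindent(i) A successful call in line 4 produces a $2d$-state.

\noindent(ii) A successful pass of the while loop turns a $k$-state into a $(k/2)$-state. Line 9 removes at most a fraction $2e^{-k}$ of the volume.
\end{proposition}

\begin{proposition}\label{prop:mix}\em
Let Assumption~\ref{as:body} hold, and let $\log(1/\delta)=\cO(\ell)$. There is a choice of $T$ for which the output of a chain has total variation distance at most $\poly(d)\sqrt\delta$ from $\nu$, where:

\noindent{\bf [Case 1. $\mu>0$]} $T=\cO(\log(d/\delta)/\mu)$.

\noindent{\bf [Case 2. $\mu=0$]} $T=\tO(k^2)$, provided that the starting point has the law $\rho$ of the current $k$-state.
\end{proposition}

\begin{tcolorbox}[colback=blue!5!white,colframe=blue!55!black]
\begin{theorem}[Sampling in sublinear depth]\label{thm:main}\em
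Let Assumption~\ref{as:body}(a) hold and let $\epsilon\in(0,1/2)$. Problem \eqref{prob:sample} can be solved in
\[d^{35/36}\log^{\cO(1)}(dR/\epsilon)\]
rounds of membership queries, with $\poly(d,\log R,1/\epsilon)$ queries and arithmetic operations in total.
\end{theorem}
\end{tcolorbox}

\begin{proof}
By Remark~\ref{rem:small}, we may assume part (b) of Assumption~\ref{as:body} and use Algorithm~\ref{alg:sample}.

\emph{Number of chains.} There are $m=\cO(\ell)$ calls. Log-concave measures have fourth moments comparable to their squared second moments. By Chebyshev's inequality, some $N_0=\poly(d,1/\epsilon)$ independent samples of $\rho'$ therefore make a call succeed with probability at least $1-\epsilon/(8m)$. We let each call run $4(N_0+N')$ chains, where $N'$ is the number of samples needed by the next call, and $N'=N_0$ for the last call. Only the calls with $\mu=0$ need samples, and there are at most $\log_2d$ of them. The total number $N_{\rm tot}$ of chains is thus $\poly(d,1/\epsilon)$.

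\emph{Correctness.} Choose an inverse-polynomial $\delta$ so that the error in Proposition~\ref{prop:mix} is at most $\epsilon/(8N_{\rm tot})$. Going through the calls in order, we may replace the outputs of the chains by independent exact samples of $\nu$, at a total cost of $\epsilon/8$ in total variation. By Lemma~\ref{lem:mass} and Hoeffding's inequality, a quarter of the samples survive in every call, except with probability $\epsilon/8$. The survivors are independent samples of $\rho'$. Those passed on are independent of those used to change coordinates. All calls succeed except with probability $\epsilon/8$.

In the last call, $\mu=0$ and $0\le f_\sigma\le b\le1$ on $\cK$. Line 15 is therefore exact rejection sampling from $\pi_{\cK}$, with acceptance probability at least $1/e$. We estimate $f_\sigma(x)$ by averaging, to accuracy $\epsilon/100$ with probability $1-\epsilon/100$. This changes each acceptance probability by a factor $1\pm\epsilon/20$, and the law of the output by at most $\epsilon/8$. Some sample is accepted except with probability $\epsilon/8$. By Proposition~\ref{prop:state}(ii), $\TV(\pi_{\cK},\pi_K)\le4e^{-d^{1/4}}\le\epsilon/8$. These errors sum to less than $\epsilon$.

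\emph{Depth.} Membership in $\cK$ costs one query to $K$. Since $\|x\|_{\cK}\le6M|x|$, bisection evaluates $f$ to inverse-polynomial accuracy in $\cO(\ell)$ rounds at any point of polynomial norm. All query points have polynomial norm, except with a probability that is negligible against the remaining error budget.

We have $B=\tO(d)$ and $\sigma=b/B$. By Theorem~\ref{thm:path}, a call has depth $\tO(d^{8/9}b^{-5/9}T^{4/9})$. Proposition~\ref{prop:mix} gives the following values, up to logarithmic factors.
\begin{center}
\begin{tabular}{|c|c|c|c|}\hline
Call & $b$ & $T$ & Depth\\\hline
line 4 & $d$ & $d$ & $d^{7/9}$\\\hline
$\sqrt d<k\le2d$ & $k$ & $k$ & $d^{8/9}k^{-1/9}$\\\hline
$d^{1/4}<k\le\sqrt d$ & $k$ & $\sqrt d$ & $d^{10/9}k^{-5/9}$\\\hline
$k\le d^{1/4}$ & $k$ & $k^2$ & $d^{8/9}k^{1/3}$\\\hline
\end{tabular}
\end{center}
The largest value is $d^{35/36}$, attained at $k=d^{1/4}$. Summing over the $\cO(\ell)$ calls completes the proof.
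\end{proof}

\begin{tcolorbox}[colback=blue!5!white,colframe=blue!55!black]
\begin{corollary}[Volume in sublinear depth]\label{cor:volume}\em
Problem \eqref{prob:volume} can be solved with the same bounds on the depth, the queries, and the arithmetic operations.
\end{corollary}
\end{tcolorbox}

\begin{proof}
We use the product estimator of~\cite{DFK}. Let $K_i=K\cap\Ball(0,2^{i/d})$ for $0\le i\le m=\lceil d\log_2R\rceil$. Then $K_0$ is the unit ball, $K_m=K$, and $\vol(K_{i-1})/\v(K_i)\ge1/2$, where $\v=\vol$. Run Theorem~\ref{thm:main} for all the $K_i$ simultaneously. For each one, draw $\cO(m^2\epsilon^{-2}\log(m/\epsilon))$ samples, with total variation errors that sum to at most $\epsilon/2$ overall. By Hoeffding's inequality, every ratio is estimated to relative error $\epsilon/(4m)$, except with total probability $\epsilon$. Divide $\vol(K_0)$ by the product of the estimates.
\end{proof}

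\section{Concluding remarks}\label{sec:end}
Sampling from a convex body and computing its volume do not require a linear number of adaptive rounds. The reason is that a diffusion path with a convex potential solves a monotone VI, and iterative regularization with a suitable outer mapping solves this VI at all times simultaneously.

The result has three limitations. First, it bounds the rounds of oracle queries, and not the depth of the arithmetic between rounds. Second, the total work is a polynomial of high degree, so we report no experiments. Third, we have no reason to believe that the exponent $35/36$ is optimal. The lower bound for parallel convex optimization is about $\sqrt d$~\cite{BJLLS}, and the optimal depth for \eqref{prob:sample} and \eqref{prob:volume} remains open.

\appendix
\section{Supplementary results and proofs}

\subsection{Proof of Lemma~\ref{lem:geom}}
(i) Let $m=d^{10}$ and $L=\{(x,y)\in\cK\times\R^m:|y|\le1-\varphi(x)/m\}$. This is a convex body. The $x$-marginal of $\pi_L$ is proportional to $(1-\varphi/m)^m1_{\cK}$, so its density is within a factor $1\pm\cO(d^{-6})$ of that of $\rho$. Its mean $\bar x$ and covariance $\Sigma$ therefore satisfy $|\bar x|\le2/d$ and $\Sigma\succeq I/4$.

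By symmetry in $y$, the covariance of $\pi_L$ is block diagonal. Apply Lemma~\ref{lem:known}(ii) to the isotropic image of $L$ and project onto $x$. This gives $\E\|\Sigma^{1/2}z\|_{\cK-\bar x}\le M_0$ with $M_0=C\log^Cd$. By Jensen's inequality, $\E\|z\|_{\cK-\bar x}\le2M_0$.

As in Remark~\ref{rem:lip}, it follows that $\cK-\bar x\supseteq\Ball(0,1/(6M_0))$. For large $d$ this ball contains $-2\bar x$, so $-\bar x\in\cK$. By convexity $\cK\supseteq\frac12(\cK-\bar x)$, and we take $M=4M_0$.

(ii) By Lemma~\ref{lem:known}(i), $\E_\rho e^{|G-\E_\rho G|/\psi_0}\le2$ for $\psi_0=C\sqrt{\log d}$. In particular $\mathrm{Var}_\rho|x|\le2\psi_0^2$. Also $\big|\E_\rho|x|^2-d\big|\le2$, so $\big|\E_\rho|x|-\sqrt d\,\big|\le C\psi_0$. Take $\psi$ to be a large constant multiple of $\psi_0$.

(iii) Let $G$ be the distance to the first set. For $t>\psi\log(2/p)$, part (ii) shows that both sets contain points with $|G-\E_\rho G|\le t$.

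\subsection{Proof of Lemma~\ref{lem:tikh}}
(i) Since $F(x_\eta)=-\eta(x_\eta-a)$, strong monotonicity gives
\[\alpha\|x_\eta-x^*\|^2\le\eta\langle a-x_\eta,x_\eta-x^*\rangle=\tfrac\eta2\big(\|x^*-a\|^2-\|x_\eta-a\|^2-\|x_\eta-x^*\|^2\big).\]
The identity shows that $\|x_\eta-a\|\le D$. The inequality then gives $\|x_\eta-x^*\|\le\eta D/\alpha$. Monotonicity between $x_\eta$ and $a$ gives $\eta\|x_\eta-a\|\le\|F(a)\|\le L_FD$.

(ii) The map $\bar y_j\mapsto\bar y_{j+1}$ is a resolvent of the $\eta$-strongly monotone mapping $F+\eta H$. It has Lipschitz constant $N/(N+1)$ and fixed point $x_\eta$. Since $\|x_{2\eta}-x_\eta\|\le2D$, the first bound follows.

Let $v_j=\bar y_{j+1}-\bar y_j$. The equation $(F+\eta H)(\bar y_{j+1})+N\eta v_j=0$ holds for $j\ge0$. By the choice of $\bar y_{-1}$, it also holds for $j=-1$. Subtract two consecutive equations and take the inner product with $v_j$. Monotonicity gives $\langle v_j-v_{j-1},v_j\rangle\le0$, that is,
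\[\|v_j\|^2+\|v_j-v_{j-1}\|^2\le\|v_{j-1}\|^2.\]
Sum over $j$, and use $\|v_{-1}\|\le D/N$ from part (i).

\subsection{Proof of Lemma~\ref{lem:step}}
We have $Q(\bar p)=\lambda(c-\bar p)$ for some $\lambda\ge0$, with $\lambda=0$ if $\|\bar p-c\|<r$. If $\lambda=0$, then $\bar p=y$. Otherwise, $\langle Q(\bar p),\bar p-y\rangle\ge0$ gives $\langle c-\bar p,\bar p-y\rangle\ge0$. In both cases, expand $\|(c-\bar p)+(\bar p-y)\|^2$.

\subsection{Proof of Lemma~\ref{lem:norm}}
Fix $i$, and let $A_l$ be the average of $x_j$ over $i-2^l<j\le i$. Then $A_0=x_i$, and
\[A_l-A_{l+1}=2^{-l-1}\sum_{i-2^l<j\le i}(x_j-x_{j-2^l}).\]
So $|A_l-A_{l+1}|\le V_l(x)^{1/2}$. Since $x_{j-n}=0$ for $j\le n$, we have $V_J(x)=\frac1n\sum_j|x_j|^2\ge|A_J|^2$. Hence $|x_i|\le\sum_lV_l(x)^{1/2}\le\sqrt{J+1}\,\|x\|$. The two-sided bound follows from the formula for $V_J$ and from $V_l(x)\le4\cdot2^{-l}\sum_j|x_j|^2$.

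Let $e=x-y$. Since $\nabla g_s$ is monotone, the sum in the last claim is at least
\[\tfrac12\sum_i\big(2-\tfrac in\big)\big(|e_i|^2-|e_{i-1}|^2\big)\ge\tfrac1{2n}\sum_i|e_i|^2\ge\tfrac1{16n}\|e\|^2.\]

\subsection{Proof of Lemma~\ref{lem:paths}}
(i) Let $X=X^s$, $X'=X^{2s}$, and $e=X-X'$. By convexity and Remark~\ref{rem:lip},
\begin{align*}
\tfrac12|e_i|^2-\tfrac12|e_{i-1}|^2&\le h\langle\nabla g_s(X_i),X_i'-X_i\rangle+h\langle\nabla g_{2s}(X_i'),X_i-X_i'\rangle\\
&\le h\big[(f_{2s}-f_s)(X_i)-(f_{2s}-f_s)(X_i')\big]\le hsB.
\end{align*}
Thus $|e_i|^2\le2sBT$ for all $i$, and $V_l(e)\le2^{-l}n\cdot8sBT=8sBT^2/u_l$.

(ii) We use Gaussian concentration for $q$ and $|\cdot|$, and a union bound. With probability at least $1-\delta/4$, for all $0\le i<i+j\le n$,
\begin{align}\label{eq:noise}
q(W_{i+j}-W_i)\lesssim B\sqrt{jh},\qquad|W_{i+j}-W_i|\lesssim\sqrt{djh}.
\end{align}
The rest of the proof is deterministic. Write $g=g_s\ge0$, $X=X^s$, $U=X-W$, and $Y_{i,j}=X_i+W_{i+j}-W_i$. Then $U_{i+j}-U_i=X_{i+j}-Y_{i,j}$ and $U_{i+j}-U_{i+j-1}=-h\nabla g(X_{i+j})$. By convexity,
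\[\tfrac12|U_{i+j}-U_i|^2-\tfrac12|U_{i+j-1}-U_i|^2\le h\big(g(Y_{i,j})-g(X_{i+j})\big).\]
Summing over $j=1,\ldots,m$, we obtain
\begin{align}\label{eq:evi}
\tfrac12|U_{i+m}-U_i|^2+h\sum_{j=1}^mg(X_{i+j})\le h\sum_{j=1}^mg(Y_{i,j}).
\end{align}

First take $i=0$. By \eqref{eq:noise}, $s\le2\sqrt T$, and $\mu T\lesssim1$, we have $g(W_j)\le sB+q(W_j)+\frac\mu2|W_j|^2\lesssim B\sqrt T$. Also $g(X_0)\le sB$. So \eqref{eq:evi} gives, for all $1\le m\le n$,
\begin{align}\label{eq:start}
|U_m|^2\lesssim mhB\sqrt T,\qquad\sum_{j=0}^mg(X_j)\lesssim mB\sqrt T.
\end{align}
In particular, $|X_i|\le|U_i|+|W_i|\lesssim B^{1/2}T^{3/4}$ for all $i$.

Now let $m=2^l$, $u=u_l\le T$, $j\le m$, and $\Delta=W_{i+j}-W_i$. The function $f_s$ also satisfies $f_s(x+v)\le f_s(x)+q(v)$. Using $d\le B$, we get
\[g(Y_{i,j})-g(X_i)\le q(\Delta)+\mu|X_i||\Delta|+\tfrac\mu2|\Delta|^2\lesssim B\sqrt u.\]
For each $j\le m$, nonnegativity of $g$ and \eqref{eq:start} give
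\[\sum_{i=0}^{n-m}\big(g(X_i)-g(X_{i+j})\big)\le\sum_{i=0}^{j-1}g(X_i)\lesssim mB\sqrt T.\]
Summing \eqref{eq:evi} over $i$ and dividing by $m$, we conclude that
\[\frac1m\sum_{i=0}^{n-m}|U_{i+m}-U_i|^2\lesssim BT\sqrt u+uB\sqrt T\lesssim BT\sqrt u.\]
The remaining terms of $V_l(U)$ are $\frac1m\sum_{j<m}|U_j|^2$. By \eqref{eq:start}, these are $\lesssim uB\sqrt T\le BT\sqrt u$.

\subsection{Proof of Lemma~\ref{lem:oracle}}
(i) Let $v=(x-c)/s$, so that $|v|\le1$. Differentiating the Gaussian density gives
\[\nabla f_s(x)=\E\Big[\frac{f(c+sz)-f(c)}s\,(z-v)\,e^{\langle z,v\rangle-|v|^2/2}\Big].\]
The integrand has second moment at most $9B^2e^{|v|^2}\E[|z+2v|^2|z+v|^2]\le CB^2d^2$, so Chebyshev's inequality applies to its empirical mean. Errors of size $\tau'$ in the values of $f$ change that mean by at most $2\tau'\sqrt d/s$ in expected norm.

(ii) We have $\langle\nabla g_\sigma(x),x\rangle\ge-g_\sigma(0)\ge-B$. It\^o's formula then gives $\E|X(t)|^2\le4BT$, so $\E|\nabla g_\sigma(X(t))|\le3B+2\mu\sqrt{BT}$. The values $X(ih)$ satisfy the implicit Euler equations up to the residuals
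\[\int_{(i-1)h}^{ih}\big(\nabla g_\sigma(X(ih))-\nabla g_\sigma(X(t))\big)dt.\]
Since $\nabla g_\sigma$ is $(3B/\sigma+\mu)$-Lipschitz, each residual has expected norm at most a polynomial times $h^{3/2}$. An implicit Euler step is nonexpansive, so the final error is at most the sum of these $n=T/h$ norms.

\subsection{Proof of Lemma~\ref{lem:mass}}
Let $y=x+\sigma z$. Almost surely, $\nabla f(y)=1_{y\notin\cK}\nabla q(y)$, $\langle\nabla q(y),y\rangle=q(y)$, and $\langle\nabla q(y),z\rangle\le q(z)$. Hence
\[\langle\nabla f_\sigma(x),x\rangle=\E\langle\nabla f(y),y-\sigma z\rangle\ge8d\Pr(y\notin\cK)-\sigma B.\]
If $x\notin\cK$, a separating hyperplane shows that $\Pr(y\notin\cK)\ge1/2$. Integration by parts and $\sigma B\le d$ now give
\[d=\E_\nu\langle\nabla f_\sigma(x)+\mu x,x\rangle\ge4d\,(1-\nu(\cK))-d+\mu\,\E_\nu|x|^2.\]
Both claims follow.

\subsection{Proof of Proposition~\ref{prop:state}}
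Throughout, $\varphi=f_\sigma+\frac\mu2|x|^2$ is the potential of $\rho'$. The unit ball with its uniform measure is a $0$-state.

(i) Let $(\cK,\rho)$ be a $2d$-state, and let $x,x'\in\cK$ realize the diameter $\Lambda$. The sets $x+\frac13(\cK-x)$ and $x'+\frac13(\cK-x')$ are at distance at least $\Lambda/3$. Each has $\rho$-measure at least $e^{-2d}3^{-d}$. By Lemma~\ref{lem:geom}(iii), $\Lambda\le24\psi d$.

The next body $\cK'$ contains $\cK$, so $\E\|z\|_{\cK'}\le M$. It lies in a copy of $\cK$ dilated by $2$, so its diameter is at most $48\psi d$. It contains the current origin, and therefore $0\le\varphi\le d+\frac\mu2(48\psi d)^2=2d$ on $\cK'$. This gives $\pi_{\cK'}\le e^{2d}\rho'$.

(ii) If $\mu=0$, the body is unchanged and $0\le\varphi\le k/4$ on it, which proves the claim.

Now let $\mu>0$ and $\cK'=\cK\cap\Ball(0,\bar r)$. By Lemma~\ref{lem:geom}(ii), $\pi_{\cK}(|x|>\bar r)\le e^k\cdot2e^{-2k}=2e^{-k}$. Hence $\pi_{\cK'}\le2e^k\rho$. Also $\E\|z\|_{\cK'}\le M+\E|z|/\bar r\le2M$, and $0\le\varphi\le d+\bar r\le d^2$ on $\cK'$. For $x\in\cK'$,
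\[\tfrac\mu2(\bar r^2-|x|^2)\le\mu\bar r(\bar r-|x|)=\tfrac k8+\tfrac{\sqrt d-|x|}{16\psi}.\]
By Jensen's inequality and Lemma~\ref{lem:geom}(ii), at every point of $\cK'$,
\begin{align*}
\frac{d\pi_{\cK'}}{d\rho'}=e^{\varphi}\,\E_{\pi_{\cK'}}e^{-\varphi}&\le e^{k/4}\,\E_{\pi_{\cK'}}e^{\mu(\bar r^2-|x|^2)/2}\\
&\le e^{3k/8}\Big(\E_{\pi_{\cK'}}e^{(\sqrt d-|x|)/\psi}\Big)^{1/16}\le e^{3k/8}(4e^k)^{1/16}\le e^{k/2}.
\end{align*}

\subsection{Proof of Proposition~\ref{prop:mix}}
Let $X(t)$ be the exact diffusion with potential $g_\sigma$, started where the chain starts.

\noindent{\bf [Case 1]} Couple $X$ with a stationary solution $X'$ driven by the same noise. Strong convexity and Lemma~\ref{lem:mass} give $\E|X(T)-X'(T)|^2\le e^{-2\mu T}\,2d/\mu$. In all calls $1/\poly(d)\le\mu\le1$. So $T=\cO(\log(d/\delta)/\mu)$ yields $\Pr(|X(T)-X'(T)|>\delta)\le\delta$, and Assumption~\ref{as:path}(c) holds.

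\noindent{\bf [Case 2]} Here $\rho'\le e^{k/4}\pi_{\cK}\le e^{2k}\rho$, and $\rho'\le2\nu$ by Lemma~\ref{lem:mass}.

We first bound $C_P(\nu)$. Let $\theta$ be a unit vector and $t_1=\psi(2k+\log4)$. By Lemma~\ref{lem:geom}(ii), the event $|\langle\theta,x\rangle-\E_\rho\langle\theta,x\rangle|\le t_1$ has $\rho'$-measure at least $1/2$. So it has $\nu$-measure at least $1/4$. By Lemma~\ref{lem:known}(v), $\mathrm{Var}_\nu\langle\theta,x\rangle\le64t_1^2$. Lemma~\ref{lem:known}(i) then gives $C_P(\nu)\lesssim k^2$.

Next we couple $\rho$ with $\rho'$. Let $t_0=3\psi\log(2e^{2k}/\delta)\lesssim k$, and let $A$ be closed with $\rho(A)>\delta$. By Lemma~\ref{lem:geom}(iii), the complement of $A^{t_0}$ has $\rho$-measure below $\delta e^{-2k}$. Hence $\rho'(A^{t_0})\ge1-\delta$. By Lemma~\ref{lem:known}(iv), there are $\xi\sim\rho$ and $\xi'\sim\rho'$ with $\Pr(|\xi-\xi'|>t_0)\le\delta$.

For a measurable set $A$, let $G=P_t(1_A-\nu(A))$, so that $|G|\le1$. By Lemma~\ref{lem:known}(iii), the bound $\rho'\le2\nu$, and the invariance of $\nu$,
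\begin{align*}
\big|\Pr(X(t_0^2+t)\in A)-\nu(A)\big|&=\big|\E\,P_{t_0^2}G(\xi)\big|\le\delta+e^{1/4}\,\E\big[(P_{t_0^2}(G^2)(\xi'))^{1/2}\big]\\
&\le\delta+e^{1/4}(2\,\E_\nu G^2)^{1/2}\le\delta+2e^{-t/C_P(\nu)}.
\end{align*}
Take $t=C_P(\nu)\log(1/\delta)$, or any known upper bound of order $\tO(k^2)$ for it. Then $T=t_0^2+t=\tO(k^2)$, and $X(T)$ is within $3\delta$ of $\nu$ in total variation.

\noindent{\bf [Both cases]} By Theorem~\ref{thm:path}, the output of IR-Path can be coupled with a sample of $\nu$ so that the two are within $2\delta$, except with probability $4\delta$. After adding $\sqrt\delta\,z$ to both, their laws are within $4\delta+\sqrt\delta$ in total variation. Adding $\sqrt\delta\,z$ changes $\nu$ by at most $\sqrt{\delta d}\,\E_\nu|\nabla g_\sigma|$ in total variation. By Remark~\ref{rem:lip} and Lemma~\ref{lem:mass}, this is at most $\sqrt{\delta d}\,(3B+\sqrt{2d\mu})\le\poly(d)\sqrt\delta$.

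\end{document}
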